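\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm,enumerate}
\usepackage{algorithm,algpseudocode}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Diag}{Diag}
\DeclareMathOperator{\Greedy}{Greedy}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\renewcommand{\hat}{\widehat}

\title{Beyond the Cube Root: Approximation Ratios for the\\ Sparse Truncated SVD and Sparse PCA}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The sparse truncated SVD (SSVD) asks for an $s_1\times s_2$ submatrix of an $m\times n$ matrix with the largest Ky Fan $k$-norm. With $s=\min\{s_1,s_2\}$, Li and Xie obtained the ratio $1/\sqrt{ks}$ in polynomial time, and $1/\sqrt s$ by solving an NP-hard subproblem. We obtain $\Omega(1/\sqrt s)$ in polynomial time for every $k$. For large $s$ the leading constant can be any prescribed number, and under the Strongish Planted Clique Hypothesis it cannot grow with $s$. We then turn to ratios that depend only on the dimension, where the best known guarantee was $n^{-1/3}$, even for rank-one sparse PCA. For every fixed $\eps>0$ we give a deterministic polynomial-time algorithm for sparse PCA with ratio $\Omega(n^{-1/4-\eps})$, and we show that the exponent $1/4$ is optimal under the planted clique conjecture. The algorithm extracts a solution from a tensor network built on hypercubes. It also yields the ratio $\Omega(n^{-3/10-\eps})$ for SSVD of fixed rank on arbitrary $n\times n$ matrices.
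\end{abstract}

\section{Introduction}
The leading singular vectors of a data matrix usually involve all of its rows and columns, which makes them hard to interpret. A common remedy is to select a small submatrix that retains as much of the leading spectrum as possible. The selection problem is NP-hard. This paper studies how well it can be approximated in polynomial time.

\subsection{Model Formulation}
Let $\|\bm B\|_{(k)}$ denote the Ky Fan $k$-norm, the sum of the $k$ largest singular values of $\bm B$ (padded with zeros if necessary). Given $\bm A\in\R^{m\times n}$ and integers $s_1\le m$, $s_2\le n$ and $k\le s:=\min\{s_1,s_2\}$, the model of Li and Xie \cite{LX21} is
\begin{equation}\label{ssvd}
\text{(SSVD)}\qquad w^*_k:=\max\big\{\|\bm A_{S,T}\|_{(k)}:\ S\subseteq[m],\ T\subseteq[n],\ |S|\le s_1,\ |T|\le s_2\big\}.
\end{equation}
If $\bm A\succeq0$ and $|S|=|T|$, then $\|\bm A_{S,T}\|_{(k)}\le\max\{\|\bm A_{S,S}\|_{(k)},\|\bm A_{T,T}\|_{(k)}\}$ \cite[Lemma 3]{LX21}. Hence every ratio for SSVD also holds for row-sparse PCA,
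\begin{equation}\label{spca}
\text{(SPCA)}\qquad \max\big\{\|\bm A_{S,S}\|_{(k)}:\ S\subseteq[n],\ |S|\le s\big\},\qquad \bm A\succeq0 .
\end{equation}
The case $k=1$ is the classical sparse PCA problem. An algorithm has \emph{ratio} $\alpha$ if it always returns a feasible solution whose value is at least $\alpha$ times the optimum. Since $w_k^*\le kw_1^*$, a ratio $\alpha$ for rank one gives the ratio $\alpha/k$ for rank $k$.

\subsection{Relevant Literature}
\textit{Approximation Algorithms.}
For rank-one SPCA, Chan, Papailiopoulos and Rubinstein \cite{CPR} proved the ratios $1/\sqrt s$ and $s/n$, the better of which is at least $n^{-1/3}$. They asked whether ideas like those that give $n^{-1/4-\eps}$ for densest subgraph \cite{BCCFV} can improve this bound. Li and Xie extended the $n^{-1/3}$ ratio to rank-one SSVD \cite{LX20}. For general $k$ they proved the ratios $1/\sqrt s$, $1/\sqrt{ks}$ and $\sqrt{s_1s_2}/(k\sqrt{mn})$ \cite[Theorems 2--4]{LX21}, and $k/s$ for SPCA. The first of these requires the exact solution of an NP-hard problem. Their tight examples concern those particular algorithms. Later results improve the ratio under assumptions on a semidefinite relaxation \cite{DZ}, or by enlarging the support \cite{IP}. To our knowledge, the worst-case ratio $n^{-1/3}$ has not been improved before.

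\textit{Hardness of Approximation.}
Rank-one SPCA has no constant ratio under the Small-Set Expansion Hypothesis \cite{CPR}. Planted clique reductions are known for detecting sparse components \cite{BR} and for certifying restricted isometry \cite{KZ,WBP}. Tang, Han and Zhang \cite{THZ} proved a planted clique lower bound of order $\sqrt{s/\log(en/s)}$ for the sparse spectral norm. Their reduction uses the centered adjacency matrix, which is indefinite. Our lower bounds treat every rank $k$, and positive semidefinite inputs, respectively.

\textit{Optimization over Product Vectors.}
Our main tool concerns the best separable state problem; see \cite{HM,AHR}. Hopkins and Tiegel \cite{HT} recently used partial contractions of a moment tensor to improve the approximation of $2\to q$ norms. Our candidates are also partial contractions, but of a deep network. Two ingredients of the analysis are known techniques. One is the iterated Cauchy--Schwarz inequality along reflections, familiar from Gowers norms and graph norms \cite{Gow,CL}. The other is the argument that the best separable value is multiplicative for separable operators \cite{HM}.

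\subsection{Summary of Main Contributions}
Our results are listed below and compared with earlier work in Table~\ref{tab}.
\begin{enumerate}[(i)]
\item For every $k$, SSVD admits the ratios $1/(17\sqrt s)$ and $\frac29\sqrt{s_1s_2/(mn)}$ in polynomial time (Theorems~\ref{thm:block} and~\ref{thm:spectral}). For large $s$, the constant $1/17$ can be replaced by any constant (Corollary~\ref{cor:any}).
\item Rank-one SPCA admits the ratio $\frac15n^{-1/4-\eps}$ in polynomial time (Theorem~\ref{thm:spca}).
\item Rank-one SSVD admits the ratio $\Omega((mn)^{-3/20-\eps})$ in polynomial time (Theorem~\ref{thm:ssvd}).
\item Under planted clique hypotheses, the order $1/\sqrt s$ in (i) is optimal for every $k$, and the exponent $1/4$ in (ii) is optimal (Theorems~\ref{thm:hards} and~\ref{thm:hardn}).
\end{enumerate}
We do not determine the optimal exponent of $n$ for general SSVD. For fixed $k$ our results place it between $1/4$ and $3/10$.

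\begin{table}[ht]
\centering
\caption{Polynomial-Time Ratios for $m=n$ and $s_1=s_2=s$, up to Constant Factors}\label{tab}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|c|c|c}
\hline
Problem & Known \cite{CPR,LX20,LX21} & This paper & Conditionally impossible\\
\hline
SSVD, any $k$ & $1/\sqrt{ks}$ & $1/\sqrt s$ & $\omega(1)/\sqrt s$\\
SSVD, any $k$ & $s/(kn)$ & $s/n$ & --\\
SSVD, any $k$ & $k^{-2/3}n^{-1/3}$ & $n^{-1/3}$ & --\\
SSVD, fixed $k$ & $n^{-1/3}$ & $n^{-3/10-\eps}$ & $n^{-1/4+\eps}$\\
SPCA, fixed $k$ & $n^{-1/3}$ & $n^{-1/4-\eps}$ & $n^{-1/4+\eps}$\\
\hline
\end{tabular}
\end{table}

\noindent\textit{Organization.}
Section~\ref{sec:pre} develops two tools. Section~\ref{sec:ssvd} treats SSVD of arbitrary rank. Section~\ref{sec:spca} improves the ratio $n^{-1/3}$, first for SPCA and then for SSVD. Section~\ref{sec:hard} gives the lower bounds, and Section~\ref{sec:end} lists the remaining questions.

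\noindent\textit{Notation.}
Vectors and matrices are bold, $[n]=\{1,\dots,n\}$, and $\bm e_a$ is a standard basis vector. A colon in a subscript selects all rows or all columns. We write $\|\cdot\|_2$ for the Euclidean and spectral norms, $\|\cdot\|_*$ for the nuclear norm, and $\|\cdot\|_F$ for the Frobenius norm. We assume $\bm A\ne\bm 0$. All our algorithms are deterministic. Their running times are counted in real arithmetic, with the SVD as a polynomial-time primitive.

\section{Preliminaries}\label{sec:pre}
\subsection{Greedy Column Selection}
Recall that $\|\bm B\|_{(k)}$ is the maximum of $\tr(\bm U^\top\bm B\bm V)$ over matrices $\bm U,\bm V$ with the same number, at most $k$, of orthonormal columns. It is therefore a norm and does not increase on passing to a submatrix. Likewise, $\|\bm B\|_*$ is at least the sum of the nuclear norms of submatrices with pairwise disjoint rows and pairwise disjoint columns.

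For a matrix $\bm B$ with at least $\ell$ columns, let $\Greedy(\bm B,\ell)$ be the set obtained from $T=\emptyset$ by adding, $\ell$ times, an index $j\notin T$ that maximizes $\|\bm B_{:,T\cup\{j\}}\|_*$. Put $\gamma:=3/\sqrt2$.

\begin{lemma}\label{lem:greedy}
Let $T=\Greedy(\bm B,\ell)$ and $L\ge\ell$. Every set $T'$ of at most $L$ columns satisfies
\[\|\bm B_{:,T'}\|_{(\ell)}\le\gamma\sqrt{L/\ell}\,\|\bm B_{:,T}\|_* .\]
\end{lemma}
\begin{proof}
We may assume $\bm B\ne\bm 0$. Let $f=\|\bm B_{:,T}\|_*>0$ and $g=f/\ell$. Some greedy step gains at most $g$. Let $T_0$ be the set just before that step, and put
\[\bm M=(\bm B_{:,T_0}\bm B_{:,T_0}^\top)^{1/2},\qquad \bm W=\bm M+\tfrac g2\bm I .\]
Note that $\tr\bm M\le f$. For a column $\bm b_j$ with $j\notin T_0$, let $\bm\Delta=(\bm M^2+\bm b_j\bm b_j^\top)^{1/2}-\bm M$. The square root is operator monotone, so $\bm\Delta\succeq0$. The greedy rule gives $\tr\bm\Delta\le g$, and hence $\bm\Delta^2\preceq g\bm\Delta$. Since $\bm b_j\bm b_j^\top=\bm M\bm\Delta+\bm\Delta\bm M+\bm\Delta^2$ and $\bm W$ commutes with $\bm M$,
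\[\bm b_j^\top\bm W^{-1}\bm b_j\le\tr\big(\bm W^{-1}(2\bm M+g\bm I)\bm\Delta\big)=2\tr\bm\Delta\le2g .\]
Also $\sum_{j\in T_0}\bm b_j^\top\bm W^{-1}\bm b_j=\tr(\bm W^{-1}\bm M^2)\le f$. Thus $\|\bm W^{-1/2}\bm B_{:,T'}\|_F^2\le f+2gL\le3fL/\ell$.

If $\bm U,\bm V$ have at most $\ell$ orthonormal columns, then $\|\bm W^{1/2}\bm U\|_F^2\le f+\ell g/2=3f/2$. Therefore
\[\tr(\bm U^\top\bm B_{:,T'}\bm V)\le\|\bm W^{1/2}\bm U\|_F\,\|\bm W^{-1/2}\bm B_{:,T'}\|_F\le\gamma\sqrt{L/\ell}\,f.\qedhere\]
\end{proof}

\subsection{Finding Product Vectors}
For a symmetric operator $\bm H$ on $\R^n\otimes\R^n$, write $\bm H[\bm x,\bm y]=(\bm x\otimes\bm y)^\top\bm H(\bm x\otimes\bm y)$ and
\[\Lambda(\bm H)=\max\{|\bm H[\bm x,\bm y]|:\ \|\bm x\|_2=\|\bm y\|_2=1\}.\]
If $\bm H^2\preceq\bm G$, then $\Lambda(\bm G)\ge\Lambda(\bm H)^2$ by Cauchy--Schwarz. The next theorem makes this inequality algorithmic when $\bm G$ is given as a sum of product terms.

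\begin{theorem}\label{thm:product}
Fix $\eps>0$. Suppose we are given a symmetric operator $\bm H$ on $\R^n\otimes\R^n$ and vectors $\bm p_i,\bm q_i\in\R^n$, $i\in[K]$, such that
\[\bm H^2\preceq\bm G:=\sum_{i\in[K]}\bm p_i\bm p_i^\top\otimes\bm q_i\bm q_i^\top .\]
Then unit vectors $\bm x,\bm y$ with $\bm G[\bm x,\bm y]\ge n^{-\eps}\Lambda(\bm H)^2$ can be found in time polynomial in $n$ and $K$.
\end{theorem}

The algorithm is a power method on a tensor power of $\R^n$. Its factors are paired anew at each step, so that $\bm H$ always acts on two factors that are not yet linked by earlier steps.

\begin{definition}
A \emph{network} of depth $d$ consists of $N$ wires, half called left and half called right, and perfect matchings $\mathcal M_1,\dots,\mathcal M_d$ between left and right wires. Each wire carries a copy of $\R^n$. The \emph{layer} $\bm L_j$ is the symmetric operator on $(\R^n)^{\otimes N}$ that applies $\bm H$ to every pair in $\mathcal M_j$, with the left wire as the first factor. The operator of the network is $\bm U=\bm L_d\cdots\bm L_1$. Reversing the order of the matchings gives the \emph{reversal}, whose operator is $\bm U^\top$. The network is \emph{separated} if, for each $j$, the two wires of every pair in $\mathcal M_j$ lie in different connected components of the graph $\mathcal M_1\cup\dots\cup\mathcal M_{j-1}$.
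\end{definition}

We need deep separated networks in which cancellation cannot make $\bm U$ small. Let $\bm\phi\in V_1\otimes\dots\otimes V_N$ be a tensor over real Euclidean spaces. Place a copy of $\bm\phi$ at each vertex of the cube $\{0,1\}^N$. Along each edge in direction $i$, contract the $i$th indices of the two copies. Call the resulting number $Z(\bm\phi)$.

\begin{lemma}\label{lem:cube}
For all unit vectors $\bm\xi_i\in V_i$, we have $Z(\bm\phi)\ge\langle\bm\phi,\bm\xi_1\otimes\dots\otimes\bm\xi_N\rangle^{2^N}$.
\end{lemma}
\begin{proof}
We use induction on $N$. For $N=0$ both sides equal the scalar $\bm\phi$. For $N\ge1$, contract the edges in direction $1$ first. Each gives the same tensor $\bm\phi'\in\bigotimes_{i\ge2}(V_i\otimes V_i)$, and $Z(\bm\phi)=Z(\bm\phi')$. Moreover,
\[\Big\langle\bm\phi',\bigotimes_{i\ge2}(\bm\xi_i\otimes\bm\xi_i)\Big\rangle=\|\bm\phi(\cdot,\bm\xi_2,\dots,\bm\xi_N)\|_2^2\ge\langle\bm\phi,\bm\xi_1\otimes\dots\otimes\bm\xi_N\rangle^2 .\]
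Now apply the induction hypothesis to $\bm\phi'$.
\end{proof}

\begin{lemma}\label{lem:network}
For each power of two $d$ there is a network of depth $d$, depending only on $d$, with the following properties.
\begin{enumerate}[(i)]
\item The network and its reversal are separated.
\item For unit vectors $\bm x,\bm y$, let $\bm\xi$ be the tensor product with $\bm x$ on every left wire and $\bm y$ on every right wire. Then $|\bm\xi^\top\bm U\bm\xi|\ge|\bm H[\bm x,\bm y]|^{dN/2}$, where $N$ is the number of wires.
\end{enumerate}
\end{lemma}
\begin{proof}
For $d=1$ take one pair of wires. Given a network of depth $d$ on the wire set $[N]$, we build one of depth $2d$.

\smallskip\noindent\textbf{Construction.}
The new wires are the $N'=N2^{N-1}$ edges of $\{0,1\}^N$. An edge in direction $i$ is left or right according as the old wire $i$ is. The edges at any vertex thus form a copy of the old wire set. Each edge has one endpoint of even weight and one of odd weight. The first $d$ layers run the old network at every even vertex. The last $d$ layers run its reversal at every odd vertex.

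\smallskip\noindent\textbf{Property (i).}
The first half consists of disjoint copies of a separated network. Consider a pair in the second half. It consists of the edges in directions $i$ and $i'$ at an odd vertex, where $\{i,i'\}$ belongs to layer $j$ of the old reversal. Let $P\subseteq[N]$ be the component of $i$ under the first $j-1$ layers of that reversal. Then $i'\notin P$.

Color each edge of the cube by $\sum_{h\in P}v_h\bmod2$, where $\bm v$ is its even endpoint. Two wires paired in the first half share their even endpoint, so they have the same color. Two wires paired earlier in the second half have directions $h,h'$ that are both in $P$ or both outside $P$. Their even endpoints differ exactly in the coordinates $h,h'$, so they too have the same color. Colors are therefore constant on the components formed by all earlier layers. The even endpoints of our pair differ exactly in the coordinates $i\in P$ and $i'\notin P$, so its two wires have different colors.

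Hence the new network is separated. Its reversal is the same construction with even and odd exchanged, and is separated as well.

\smallskip\noindent\textbf{Property (ii).}
Let $\bm U'$ and $\bm\xi'$ belong to the new network. By Lemma~\ref{lem:cube},
\[\bm\xi'^\top\bm U'\bm\xi'=\Big\langle\bigotimes_{\bm v\text{ odd}}\bm U\bm\xi,\ \bigotimes_{\bm v\text{ even}}\bm U\bm\xi\Big\rangle=Z(\bm U\bm\xi)\ge(\bm\xi^\top\bm U\bm\xi)^{2^N}\ge|\bm H[\bm x,\bm y]|^{2^NdN/2}.\]
The last exponent equals $(2d)N'/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
We may assume $\Lambda:=\Lambda(\bm H)>0$. Take the network of Lemma~\ref{lem:network} with $d\ge2/\eps$, and let $\kappa=n^{-2/d}\Lambda^2$. Property (ii) gives $\|\bm U\|_F^2\ge\|\bm U\|_2^2\ge\Lambda^{dN}$. So one of the $n^N$ standard basis tensors $\bm e$ satisfies
\[\|\bm U\bm e\|_2^2\ge n^{-N}\Lambda^{dN}=\kappa^{dN/2}.\]
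Consequently, for some $j$ the tensor $\bm\psi=\bm L_{j-1}\cdots\bm L_1\bm e$ satisfies $\|\bm L_j\bm\psi\|_2^2\ge\kappa^{N/2}\|\bm\psi\|_2^2>0$.

Order the $N/2$ pairs of $\mathcal M_j$. Let $Y_t=\bm\psi^\top(\bm G^{\otimes t}\otimes\bm I)\bm\psi$, where $\bm G$ acts on the first $t$ pairs. Since $\bm L_j^2=(\bm H^2)^{\otimes N/2}\preceq\bm G^{\otimes N/2}$, we have $Y_{N/2}\ge\kappa^{N/2}Y_0>0$. All $Y_t$ are positive, because $Y_t\le\|\bm G\|_2Y_{t-1}$. Thus $Y_t\ge\kappa Y_{t-1}>0$ for some $t$.

Contract each of the first $t-1$ pairs of $\bm\psi$ with one of the vectors $\bm p_i\otimes\bm q_i$. Contract each wire of the pairs after the $t$th with a standard basis vector. Every such choice leaves a vector $\bm\zeta\in\R^n\otimes\R^n$ on the $t$th pair. Summing over all choices gives
\[\sum\|\bm\zeta\|_2^2=Y_{t-1},\qquad\sum\bm\zeta^\top\bm G\bm\zeta=Y_t .\]
So some $\bm\zeta\ne\bm0$ has $\bm\zeta^\top\bm G\bm\zeta\ge\kappa\|\bm\zeta\|_2^2\ge n^{-\eps}\Lambda^2\|\bm\zeta\|_2^2$.

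The tensor $\bm\psi$ factors over the components of $\mathcal M_1\cup\dots\cup\mathcal M_{j-1}$. Contracting a single wire with a vector preserves this factorization. The two remaining wires lie in different components, so $\bm\zeta$ is a multiple of $\bm x\otimes\bm y$ for unit vectors $\bm x,\bm y$.

The algorithm enumerates $\bm e$, $j$, $t$ and all contractions, and returns the best pair $(\bm x,\bm y)$. This takes $d(2nK)^{O(N)}$ operations, and $d$ and $N$ depend only on $\eps$.
\end{proof}

\section{Approximation Algorithms of SSVD}\label{sec:ssvd}
This section gives two selection algorithms whose ratios do not depend on $k$. Transposing $\bm A$ if necessary, we assume $s=s_1\le s_2$.

\subsection{Block Selection}
Algorithm~\ref{alg:block} packs disjoint blocks of $t$ rows, each with an equal share of the column budget. The blocks may use up rows or columns that an optimal solution needs. To allow for this, the algorithm also reselects the columns for the chosen rows, and the rows for the chosen columns.

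\begin{algorithm}[ht]
\caption{Block Selection for SSVD \eqref{ssvd}}\label{alg:block}
\begin{algorithmic}[1]
\State \textbf{Input:} $\bm A\in\R^{m\times n}$ and integers $1\le t\le k\le s_1\le s_2$
\State Let $q=\lfloor k/t\rfloor$, $\ell=\lfloor s_2/q\rfloor$ and $S=T=\emptyset$
\For{$a=1,\dots,q$}
\State For each $t$-set $P\subseteq[m]\setminus S$, compute $Q(P)=\Greedy(\bm A_{P,[n]\setminus T},\ell)$
\State Choose $P$ maximizing $\|\bm A_{P,Q(P)}\|_*$, and call the maximum $g_a$
\State Add $P$ to $S$ and $Q(P)$ to $T$
\EndFor
\State Let $T'=\Greedy(\bm A_{S,:},s_2)$ and $S'=\Greedy((\bm A_{:,T})^\top,k)$
\State \textbf{Output:} The best of $(S,T)$, $(S,T')$ and $(S',T)$
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:block}
Algorithm~\ref{alg:block} has ratio $\frac1{17}\sqrt{t/s}$ for SSVD and runs in time $m^t(mn)^{O(1)}$.
\end{theorem}
\begin{proof}
We have $qt\le k$ and $q\ell\le s_2$, so every round can be carried out and all candidates are feasible. Also $\ell\ge t$ and $s_2/\ell\le2q$. The running time is clear. Each candidate has at most $k$ rows, so its objective value is its nuclear norm.

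Let $\hat w$ be the output value and let $(S^*,T^*)$ be optimal. The triangle inequality gives
\begin{equation}\label{eq:split}
w_k^*\le\|\bm A_{S,T^*}\|_{(k)}+\|\bm A_{S^*,T}\|_{(k)}+\|\bm A_{S^*\setminus S,\,T^*\setminus T}\|_{(k)} .
\end{equation}
By Lemma~\ref{lem:greedy}, applied to the selections of $T'$ and $S'$, the first two terms are at most $\gamma\hat w$ and $\gamma\sqrt{s/k}\,\hat w$.

There is a set $R\subseteq S^*\setminus S$ with $|R|\le k$ such that the third term is at most $\gamma\sqrt{s/k}\,\|\bm A_{R,T^*\setminus T}\|_*$. Indeed, take all of $S^*\setminus S$ if it has at most $k$ elements, and use Lemma~\ref{lem:greedy} otherwise. Split $R$ into at most $\lceil k/t\rceil\le2q$ groups of size at most $t$.

The blocks are disjoint, so $\sum_ag_a\le\hat w$, and some round has $g_a\le\hat w/q$. Each group lies in a $t$-set $P$ examined in that round, when all columns of $T^*\setminus T$ were available. As $t\le\ell$, Lemma~\ref{lem:greedy} gives
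\[\|\bm A_{P,T^*\setminus T}\|_*\le\gamma\sqrt{s_2/\ell}\,g_a\le3\hat w/\sqrt q .\]
Summing over the groups, $\|\bm A_{R,T^*\setminus T}\|_*\le6\sqrt{k/t}\,\hat w$. So the third term of \eqref{eq:split} is at most $6\gamma\sqrt{s/t}\,\hat w$. Altogether $w_k^*\le8\gamma\sqrt{s/t}\,\hat w$, and $8\gamma<17$.
\end{proof}

Taking $t=1$ gives the ratio $1/(17\sqrt s)$ on all instances. For large $s$, polynomial time suffices to exceed the guarantee of the NP-hard algorithm in \cite{LX21} by any constant factor.

\begin{corollary}\label{cor:any}
For every $\beta\ge1$ there are an integer $s_0$ and a polynomial-time algorithm with ratio $\beta/\sqrt s$ on all SSVD instances with $s\ge s_0$, for every $k$.
\end{corollary}
\begin{proof}
See Appendix~\ref{app:any}.
\end{proof}

\subsection{Spectral Selection}
The second algorithm has two steps. Let $\bm U$ hold the top $k$ left singular vectors of $\bm A$, and select $T=\Greedy(\bm U^\top\bm A,s_2)$. Then let $\bm V$ hold the top $k$ right singular vectors of $\bm A_{:,T}$, and select $S=\Greedy((\bm A_{:,T}\bm V)^\top,s_1)$.

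\begin{theorem}\label{thm:spectral}
Spectral selection has ratio $\frac29\sqrt{s_1s_2/(mn)}$. The better of its output and that of Algorithm~\ref{alg:block} with $t=1$ has ratio $\frac1{11}(mn)^{-1/6}$.
\end{theorem}
\begin{proof}
The matrix $\bm U^\top\bm A$ has $k\le s_2$ rows. Lemma~\ref{lem:greedy} with $L=n$ gives
\[\|\bm A_{:,T}\|_{(k)}\ge\|\bm U^\top\bm A_{:,T}\|_*\ge\gamma^{-1}\sqrt{s_2/n}\,\|\bm A\|_{(k)} .\]
In the same way, $\|\bm A_{S,T}\|_{(k)}\ge\gamma^{-1}\sqrt{s_1/m}\,\|\bm A_{:,T}\|_{(k)}$. The first claim follows from $\|\bm A\|_{(k)}\ge w_k^*$. The larger of the two ratios is at least
\[\Big(\frac1{17\sqrt s}\Big)^{2/3}\Big(\frac{2s}{9\sqrt{mn}}\Big)^{1/3}\ge\frac{(mn)^{-1/6}}{11}.\qedhere\]
\end{proof}

\section{Network Algorithms for Sparse PCA and SSVD}\label{sec:spca}
In this section $k=1$. Dividing the ratios by $k$ gives ratios for rank $k$, so the exponents remain valid for $k=n^{o(1)}$.

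\subsection{Network Algorithm of SPCA}
We apply Theorem~\ref{thm:product} with one factor encoding the indicator of a support, and the other encoding its principal direction. Algorithm~\ref{alg:spca} builds $\bm H$ so that the optimal support and direction have a large value. It builds $\bm G$ so that any product vector with a large value can be rounded to a good support. For the rounding, it removes the large entries of $\bm A$ and rescales the first factor.

\begin{algorithm}[ht]
\caption{Network Algorithm for SPCA \eqref{spca} with $k=1$}\label{alg:spca}
\begin{algorithmic}[1]
\State \textbf{Input:} An $n\times n$ matrix $\bm A\succeq0$, an integer $s\in[n]$, and $\eps>0$
\State For each $a\in[n]$, sort the indices $b$ by decreasing $|A_{ab}|$ and cut the list into consecutive blocks $B_{a,1},B_{a,2},\dots$ of size $s$ (the last may be smaller)
\State Rescale $\bm A$ so that the maximum of $\|\bm A_{B,B}\|_2$ over these blocks $B$ is $1$
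\State Let $\rho=\|\bm A\|_2$, and let $\bm C=\bm A^{1/2}$ have columns $\bm c_1,\dots,\bm c_n$
\State Let $E_{ab}=A_{ab}$ if $A_{ab}^2\le\rho/s$ and $E_{ab}=0$ otherwise, and let $\bm D_a=\Diag(\bm E_{a,:})$
\State Let $\bm M=\bm I+\rho^{-1}\sum_a\bm D_a\bm A\bm D_a$ and $\bm R=\bm M^{-1/2}$, and define
\[\bm H(\bm x\otimes\bm y)=\sum_a(\bm c_a^\top\bm y)\,(\bm R\bm e_a)\otimes(\bm C\bm D_a\bm R\bm x),\qquad
\bm G=\sum_a\bm R\bm D_a\bm A\bm D_a\bm R\otimes\bm c_a\bm c_a^\top\]
\State Compute unit vectors $\hat{\bm x},\hat{\bm y}$ by Theorem~\ref{thm:product}
\State Let $\hat S$ index the $s$ largest values of $|\bm c_a^\top\hat{\bm y}|$
\State \textbf{Output:} The best of $\hat S$ and the blocks $B_{a,i}$
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:spca}
For fixed $\eps>0$, Algorithm~\ref{alg:spca} runs in polynomial time. Its output value $\hat w$ and the optimal value $\theta$ of rank-one SPCA satisfy
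\begin{equation}\label{eq:main}
\theta^4\ \le\ 200\,n^{\eps}\,s\,\|\bm A\|_2\,\hat w^3\ \le\ 400\,n^{1+\eps}\,\hat w^4 .
\end{equation}
In particular, it has ratio $\frac15n^{-1/4-\eps}$.
\end{theorem}
\begin{proof}
The running time follows from Theorem~\ref{thm:product}. Since \eqref{eq:main} is homogeneous, we work with the rescaled matrix, for which $\hat w\ge1$.

\smallskip\noindent\textbf{Consequences of the Rescaling.}
Every block $B$ satisfies $\sum_{b\in B}\bm c_b\bm c_b^\top\preceq\bm I$. Summing over the blocks of one row gives $\rho\le\lceil n/s\rceil\le2n/s$, which proves the second inequality in \eqref{eq:main}. Every index lies in a block, so $\|\bm c_a\|_2\le1$. Using $A_{ab}=\bm c_a^\top\bm c_b$, and the fact that $B_{a,1}$ holds the largest entries of row $a$, we get
\begin{equation}\label{eq:rows}
\sum_{b\in[n]}A_{ab}^2\le\rho,\qquad\sum_{b\in T}A_{ab}^2\le1\quad\text{whenever }|T|\le s .
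\end{equation}
By the first bound, a row of $\bm A-\bm E$ has fewer than $s$ nonzero entries. By the second, it has Euclidean norm at most $1$. Its nonzero entries exceed $\sqrt{\rho/s}$ in absolute value, so their absolute values sum to at most $\sqrt{s/\rho}$. As $\bm A-\bm E$ is symmetric, $\|\bm A-\bm E\|_2\le\sqrt{s/\rho}$.

If $\theta^2\le4s/\rho$, then $\theta\le\rho$ gives $\theta^4\le4s\rho$, and we are done. We may therefore assume
\begin{equation}\label{eq:trunc}
\|\bm A-\bm E\|_2\le\theta/2 .
\end{equation}
For $b\in B_{a,1}$ we have $E_{ab}^2\le\rho/s$. For $b\in B_{a,i}$ with $i\ge2$, the value $E_{ab}^2$ is at most the average of $A_{ab'}^2$ over $b'\in B_{a,i-1}$. Hence, by \eqref{eq:rows},
\begin{equation}\label{eq:local}
\|\bm D_a\bm A\bm D_a\|_2=\Big\|\sum_bE_{ab}^2\bm c_b\bm c_b^\top\Big\|_2\le\sum_i\max_{b\in B_{a,i}}E_{ab}^2\le\frac{2\rho}s .
\end{equation}

\smallskip\noindent\textbf{Hypotheses of Theorem~\ref{thm:product}.}
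The bilinear form of $\bm H$ is
\begin{equation}\label{eq:form}
(\bm x'\otimes\bm y')^\top\bm H(\bm x\otimes\bm y)=\sum_{a,b}E_{ab}\,(\bm R\bm x')_a(\bm c_a^\top\bm y)\,(\bm R\bm x)_b(\bm c_b^\top\bm y').
\end{equation}
It is symmetric because $\bm E$ is. Write $\bm H=(\bm R\otimes\bm I)\bm F$, where
\[\bm F(\bm x\otimes\bm y)=\sum_a(\bm c_a^\top\bm y)\,\bm e_a\otimes(\bm C\bm D_a\bm R\bm x).\]
The $\bm e_a$ are orthonormal, so $\bm F^\top\bm F=\bm G$. Since $\bm R^2\preceq\bm I$, we get $\bm H^2=\bm H^\top\bm H\preceq\bm G$. Finally, $\bm G$ has the required form, with the $n^2$ pairs $(\bm p,\bm q)=(\bm R\bm D_a\bm c_b,\ \bm c_a)$.

\smallskip\noindent\textbf{A Product Vector with Large Value.}
Let $S$ be an optimal support, and let $\bm u$ be a unit top eigenvector of $\bm A_{S,S}$, extended by zeros. Let $\bm z$ be the indicator vector of $S$. By \eqref{eq:rows}, $\|\bm C_{:,S}\bm C_{:,S}^\top\|_F=\|\bm A_{S,S}\|_F\le\sqrt s$. Also $\|(\bm A-\bm E)_{S,:}\|_F\le\sqrt s$ and $\|\bm C\|_2=\sqrt\rho$. Therefore
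\[\Big(\sum_a\bm z^\top\bm D_a\bm A\bm D_a\bm z\Big)^{1/2}=\|\bm C_{:,S}\bm E_{S,:}\|_F\le\|\bm C_{:,S}\bm C_{:,S}^\top\bm C\|_F+\|\bm C_{:,S}(\bm A-\bm E)_{S,:}\|_F\le2\sqrt{\rho s},\]
and so $\bm z^\top\bm M\bm z\le5s$. Consider the unit vectors
\[\bm x=\bm R^{-1}\bm z/\sqrt{\bm z^\top\bm M\bm z},\qquad\bm y=\bm C\bm u/\sqrt\theta .\]
For $a\in S$ we have $\bm c_a^\top\bm y=\sqrt\theta\,u_a$. By \eqref{eq:form} and \eqref{eq:trunc},
\begin{equation}\label{eq:signal}
\Lambda(\bm H)\ge\bm H[\bm x,\bm y]=\frac{\theta\,\bm u^\top\bm E\bm u}{\bm z^\top\bm M\bm z}\ge\frac{\theta^2}{10s}.
\end{equation}

\smallskip\noindent\textbf{Rounding.}
Put $\pi_a=\hat{\bm x}^\top\bm R\bm D_a\bm A\bm D_a\bm R\hat{\bm x}$. By \eqref{eq:local}, $0\le\pi_a\le2\rho/s$. Moreover $\sum_a\pi_a=\rho\,\hat{\bm x}^\top(\bm I-\bm R^2)\hat{\bm x}\le\rho$. The weights $s\pi_a/(2\rho)$ thus lie in $[0,1]$ and have sum at most $s$. By the choice of $\hat S$,
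\[\bm G[\hat{\bm x},\hat{\bm y}]=\sum_a\pi_a(\bm c_a^\top\hat{\bm y})^2\le\frac{2\rho}s\sum_{a\in\hat S}(\bm c_a^\top\hat{\bm y})^2\le\frac{2\rho}s\|\bm A_{\hat S,\hat S}\|_2\le\frac{2\rho}s\,\hat w .\]
By Theorem~\ref{thm:product} and \eqref{eq:signal}, the left side is at least $n^{-\eps}\theta^4/(100s^2)$. Hence $\theta^4\le200n^\eps s\rho\,\hat w$. Since $\hat w\ge1$, this proves \eqref{eq:main}.
\end{proof}

\subsection{Extension to Arbitrary Matrices}
The first inequality in \eqref{eq:main} is stronger when the spectral norm is small. We exploit this by applying it to one band of singular values at a time.

\begin{algorithm}[ht]
\caption{Network Algorithm for SSVD \eqref{ssvd} with $k=1$}\label{alg:ssvd}
\begin{algorithmic}[1]
\State \textbf{Input:} $\bm A\in\R^{m\times n}$, integers $s_1\le s_2$, and $\eps>0$
\State For each row, list that row together with the columns of its $s_2$ largest absolute entries
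\State Partition $[m]$ into $\lceil m/s_1\rceil$ blocks of size at most $s_1$, and $[n]$ likewise using $s_2$
\For{$\lambda=2^{-j}\|\bm A\|_2$ with $0\le j<J:=\lceil\log_2(2\sqrt{mn})\rceil$}
\State Let $\bm A_\lambda$ be the part of the SVD of $\bm A$ with singular values in $(\lambda/2,\lambda]$; skip $\lambda$ if $\bm A_\lambda=\bm0$
\State Run Algorithm~\ref{alg:spca} on $(\bm A_\lambda^\top\bm A_\lambda,s_2)$, and list its output paired with each row block
\State Run Algorithm~\ref{alg:spca} on $(\bm A_\lambda\bm A_\lambda^\top,s_1)$, and list its output paired with each column block
\EndFor
\State \textbf{Output:} The best listed submatrix of $\bm A$
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:ssvd}
For fixed $\eps>0$, Algorithm~\ref{alg:ssvd} runs in polynomial time and has ratio $\Omega((mn)^{-3/20-\eps})$ for rank-one SSVD.
\end{theorem}
\begin{proof}
Let $\hat w$ be the output value. Write $\theta=w_1^*=\bm u^\top\bm A\bm v$, where $\bm u,\bm v$ are unit vectors with at most $s_1,s_2$ nonzero entries. By Step 2, every row of an optimal submatrix has norm at most $\hat w$. So $\theta^2\le s_1\hat w^2$, and
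\begin{equation}\label{eq:star}
(\theta/\hat w)^8\le(s_1s_2)^2 .
\end{equation}
Since $\|\bm A\|_2\le\sqrt{mn}\,\theta$, the bands with $\lambda>\theta/2$ contain all singular values above $\theta/2$. The rest of the SVD contributes at most $\theta/2$ to $\bm u^\top\bm A\bm v$. Hence $\bm u^\top\bm A_\lambda\bm v\ge\theta/(2J)$ for some $\lambda>\theta/2$. Writing the SVD as $\bm A_\lambda=\sum_i\sigma_i\bm u_i\bm v_i^\top$, we obtain
\begin{equation}\label{eq:band}
\|\bm A_\lambda^\top\bm u\|_2\,\|\bm A_\lambda\bm v\|_2\ge\sum_i\sigma_i^2\,|\bm u^\top\bm u_i|\,|\bm v^\top\bm v_i|\ge\frac{\lambda\theta}{4J}.
\end{equation}
The SPCA instance in Step 6 has optimum at least $\|\bm A_\lambda\bm v\|_2^2$. Since $\bm A_\lambda^\top\bm A_\lambda\preceq\bm A^\top\bm A$, its output $T$ has value at most $\|\bm A_{:,T}\|_2^2$. Summing over the row blocks bounds this by $(2m/s_1)\hat w^2$. Step 7 is symmetric, so \eqref{eq:main} gives
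\[\|\bm A_\lambda\bm v\|_2^8\le200n^\eps s_2\lambda^2(2m/s_1)^3\hat w^6,\qquad
\|\bm A_\lambda^\top\bm u\|_2^8\le200m^\eps s_1\lambda^2(2n/s_2)^3\hat w^6 .\]
Multiply these bounds, and use \eqref{eq:band} and $\lambda>\theta/2$. The result is
\[(\theta/\hat w)^{12}=O\big(J^8(mn)^{3+\eps}(s_1s_2)^{-2}\big).\]
Multiplying by \eqref{eq:star} gives $(\theta/\hat w)^{20}=O(J^8(mn)^{3+\eps})$, as required.
\end{proof}

\section{Tightness of the Approximation Ratios}\label{sec:hard}
The bounds in this section apply to all polynomial-time algorithms, and both are conditional. The planted clique problem with parameter $\delta\in(0,1/2)$ asks to distinguish $G(N,1/2)$ from $G(N,1/2)$ with a clique planted on $\lceil N^{1/2-\delta}\rceil$ random vertices. The answer must be correct with probability at least $2/3$ in each case. The \emph{planted clique conjecture} says that for every $\delta$, no randomized polynomial-time algorithm does so. The \emph{Strongish Planted Clique Hypothesis} (SPCH) \cite{MRS} says that for some $\delta$, no algorithm does so in time $N^{o(\log N)}$.

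The first bound complements Corollary~\ref{cor:any}.

\begin{theorem}\label{thm:hards}
Assume SPCH. Let $k(s)\in[s]$ be any computable function, and let $\beta(s)\to\infty$. No polynomial-time algorithm has ratio $\beta(s)/\sqrt s$ on the SSVD instances with $s_1=s_2=s$ and $k=k(s)$ for all large $s$.
\end{theorem}
\begin{proof}
See Appendix~\ref{app:hard}.
\end{proof}

The second bound complements Theorem~\ref{thm:spca}. It uses the following case of the restricted isometry theorem for bounded orthonormal systems \cite{RV}, \cite[Theorem 12.31]{FR}. Let $\bm W\in\{\pm1\}^{d\times n}$ have independent, identically distributed rows whose second moment matrix is $\bm I$. If $d\ge c_0s\ln^4n$ for a suitable absolute constant $c_0$, then with probability $1-o(1)$ as $n\to\infty$,
\begin{equation}\label{eq:rip}
\|\bm W_{:,S}\|_2^2\le2d\qquad\text{for all }|S|\le s .
\end{equation}
We apply this to entrywise products of columns of a signed adjacency matrix. B{\l}asiok, Buhai, Kothari and Steurer \cite{BBKS} used the same application in an algorithm for semirandom planted clique.

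\begin{theorem}\label{thm:hardn}
Assume the planted clique conjecture, and fix $k\ge1$ and $\eps\in(0,1/4)$. No polynomial-time algorithm has ratio $\Omega(n^{-1/4+\eps})$ for SPCA of rank $k$. The same holds for SSVD on $n\times n$ matrices.
\end{theorem}
\begin{proof}
Let $\delta=\eps/2$. Given a graph on $N$ vertices, let $X_{ij}=1$ for edges and $X_{ij}=-1$ for non-edges. Fix disjoint vertex sets $V_0,V_1,V_2$ of size $d=\lfloor N/3\rfloor$, and define
\[W_{i,(j,l)}=X_{ij}X_{il},\qquad i\in V_0,\quad(j,l)\in V_1\times V_2 .\]
Put $\bm A=\bm W^\top\bm W$, so that $n=d^2$. Let $r=\lfloor N^{1/2-\delta}/4\rfloor$ and $s=r^2$.

For $G(N,1/2)$, the rows of $\bm W$ are independent and identically distributed, with second moment matrix $\bm I$. Also $d\ge c_0s\ln^4n$ for large $N$. By \eqref{eq:rip}, the optimum is at most $2kd$ with probability $1-o(1)$.

In the planted case, each of $V_0,V_1,V_2$ contains at least $r$ clique vertices with probability $1-o(1)$. Then $\bm W$ has an all-ones $r\times r^2$ submatrix, and the optimum is at least $r^3$.

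The gap is $r^3/(2kd)=\Omega(n^{1/4-3\eps/4})$. An algorithm with the stated ratio would therefore distinguish the two cases, by comparing its output value with $2kd$.
\end{proof}

\section{Conclusions}\label{sec:end}
Under planted clique hypotheses, the best polynomial-time ratio for SSVD in terms of the sparsity has order $1/\sqrt s$ for every rank, and the best exponent of $n$ for SPCA of fixed rank is $1/4$. Three questions remain open. For arbitrary matrices and fixed rank, we prove the exponent $3/10$ and do not know whether $1/4$ is attainable. For a bound that is uniform in $k$, our exponent is $1/3$. Finally, the number of wires in Lemma~\ref{lem:network} is a tower of height $\Theta(\log(1/\eps))$, so the network algorithms are of theoretical interest only. It would be useful to find smaller separated networks with the same lower bound.

\appendix
\section{Proofs}
\subsection{Proof of Corollary~\ref{cor:any}}\label{app:any}
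Let $t=\lceil(17\beta)^2\rceil$ and $s_0=\lceil(\beta t)^4\rceil$. If $k\ge t$, apply Theorem~\ref{thm:block}.

Suppose $k<t$. For each nonzero $\bm x\in\{0,\pm1\}^m$ with at most $s_0$ nonzero entries, form a candidate. Its rows are the support of $\bm x$, and its columns index the $s_2$ largest absolute entries of $\bm A^\top\bm x$. Return the best candidate.

Let $(S^*,T^*)$ be optimal for rank one, with $|S^*|=s\ge s_0$. Let $\bm u,\bm v$ be unit top singular vectors of $\bm A_{S^*,T^*}$, extended by zeros. If $\bm x$ is supported in $S^*$, its candidate has spectral norm at least
\[\bm x^\top\bm A\bm v/\|\bm x\|_2=w_1^*\,\bm x^\top\bm u/\|\bm x\|_2 .\]
Number the elements of $S^*$ so that $|u_1|\ge\dots\ge|u_s|$. Let $\bm x$ carry the signs of $\bm u$ on the first coordinate, or on the first $s_0$ coordinates, counting the sign of zero as $1$. The two resulting values of $\bm x^\top\bm u/\|\bm x\|_2$ have product
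\[\frac{|u_1|}{\sqrt{s_0}}\sum_{i\le s_0}|u_i|\ge\frac1{\sqrt{s_0}}\sum_{i\le s_0}u_i^2\ge\frac{\sqrt{s_0}}s .\]
One of them is thus at least $s_0^{1/4}/\sqrt s\ge\beta t/\sqrt s$. The claim follows from $w_k^*\le tw_1^*$. \qed

\subsection{Proof of Theorem~\ref{thm:hards}}\label{app:hard}
We use two known results.
\begin{enumerate}[(i)]
\item Under SPCH, no algorithm with running time $f(s)n^{O(1)}$, for any function $f$, approximates the densest $s$-vertex subgraph within a factor $o(s)$. This holds even on graphs promised to contain an $s$-clique \cite[Theorem 1]{MRS}.
\item In time $2^{O(s)}n^{O(1)}$ one can list maps $[n]\to[s]$ such that every $s$-set is mapped injectively by one of them \cite{AYZ}.
\end{enumerate}
Suppose that an algorithm with ratio $\beta(s)/\sqrt s$ exists. Take a graph on $[n]$ that contains an $s$-clique. We may assume that $s$ is large, since bounded $s$ can be handled by enumeration.

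Let $h$ be the power of two with $k/2<h\le k$, and let $\bm W$ be an $h\times h$ Hadamard matrix. Reduce each map in (ii) modulo $h$ to obtain a coloring $\chi:[n]\to[h]$. For each coloring, let $A_{ij}=W_{\chi(i),\chi(j)}$ if $i=j$ or $ij$ is an edge, and let $A_{ij}=0$ otherwise. Run the algorithm on each of these matrices.

For some coloring, the clique has at least $\lfloor s/h\rfloor$ vertices of every color. Up to permutation, $\bm A$ then contains the Kronecker product of $\bm W$ with the all-ones matrix of order $\lfloor s/h\rfloor$. Hence
\[w_k^*\ge h^{3/2}\lfloor s/h\rfloor\ge s\sqrt k/3 .\]
The corresponding output $(S,T)$ satisfies
\[\|\bm A_{S,T}\|_F^2\ge\|\bm A_{S,T}\|_{(k)}^2/k\ge\beta(s)^2s/9 .\]
The left side is at most $s+2e$, where $e$ is the number of edges inside $S\cup T$. Thus $e=\Omega(\beta(s)^2s)$. Since $|S\cup T|\le2s$, averaging shows that some subset of at most $s$ of these vertices spans at least $e/6$ edges. We find it by trying all subsets. This approximates the densest $s$-vertex subgraph within a factor $O(s/\beta(s)^2)=o(s)$ in time $f(s)n^{O(1)}$, contradicting (i). \qed

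\end{document}
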